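\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{pr}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem*{notat}{Notation}
\newcommand\z{\mathbb{Z}}
\newcommand\q{\mathbb{Q}}
\newcommand\ff{\mathbb{F}}
\newcommand\A{\mathbf{A}}
\newcommand\W{\mathbf{W}}
\newcommand\pp{\mathbf{p}}
\newcommand\cc{\mathcal{C}}
\DeclareMathOperator\Sp{Sp}
\DeclareMathOperator\spe{Spec}
\DeclareMathOperator\gal{Gal}
\DeclareMathOperator\en{End}
\DeclareMathOperator\tr{Tr}

\begin{document}

\title{Weights for $\ell$-adic sheaves in mixed characteristic; sharp bounds at primes of bad reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

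\begin{abstract}
We prove an analogue over $p$-adic fields of parts (i)--(iv) of Deligne's conjecture on lisse sheaves, with optimal bounds. Let $L$ be an indecomposable lisse $\ell$-adic sheaf of rank $r$, with determinant of finite order, on a normal variety over a $p$-adic field, $\ell\ne p$. Nothing is assumed about the reduction of the variety or the origin of $L$. Then the Frobenius eigenvalues of $L$ at all closed points are Weil numbers of rational weight, and their characteristic polynomials are defined over one number field. At each point the sum of any $i$ weights is at most $i(r-i)$, and the sum of any $i$ slopes is at most $i(r-i)/2$. An irreducible $L$ is pure if and only if all its stalks are potentially unramified.

It follows that every constructible complex on a scheme of finite type over $\z_p$ is a direct sum of twists of mixed ones. Over number fields we obtain bounds for the stalks of arithmetic local systems at all finite places not dividing $\ell$, including the bad ones.
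\end{abstract}

\tableofcontents

\section*{Introduction}

This paper determines how large the weights and slopes of an arbitrary $\ell$-adic local system can be at a prime of bad reduction. Let $X$ be a normal connected variety over a finite extension of $\q_p$, where $p\neq\ell$. Let $L$ be an indecomposable lisse $\overline{\q}_\ell$-sheaf on $X$ of rank $r$ whose determinant has finite order. A closed point $x$ has a local residue field; let $q$ be the cardinality of the residue field of the latter. We prove (Theorem \ref{tmain}) that the eigenvalues $\alpha_1,\dots,\alpha_r$ of a Frobenius lift on $L_x$ are $q$-Weil numbers and are units away from $p$. In any ordering, their weights $w_j$ and their $p$-adic valuations satisfy
\begin{equation}\label{eintro}
w_1+\dots+w_i\le i(r-i),\qquad \frac{v(\alpha_1\cdots\alpha_i)}{v(q)}\le \frac{i(r-i)}2 .
\end{equation}
Symmetric powers of the cohomology of a Tate curve attain both bounds. We also prove a refinement in terms of the monodromy group, the existence of a number field of coefficients, and a criterion for purity.

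Here is why one wants such a statement. Bondarko \cite{bon} defined weights for motives over a very general base, and compared them with weights of sheaves over finite fields and over $\q$. Over $\q$ the comparison uses Huber's category \cite{hub}, in which one may discard finitely many primes at each step. Deligne's theorem on the stability of mixed complexes (\S6.1 of \cite{weil2}) has the same feature. Over a finite field, on the other hand, \emph{every} sheaf has weights up to constant twists, by L. Lafforgue's proof \cite{laf} of Conjecture 1.2.10 of \cite{weil2}. Our results extend this to the discarded primes. For a sheaf of geometric origin, the first bound in (\ref{eintro}) is what the weight-monodromy conjecture predicts. We prove it without that conjecture and without geometric origin.

The proof is a maximum principle on the special fibre of a semistable curve. The sheaves that $L$ induces on the components are usually decomposable, so the bounds known over finite fields do not apply to them. We look instead at the points where the sum of the $i$ largest slopes is maximal. If all of these points have a large gap after the $i$-th slope, then the maximum spreads from one component to the next. The resulting splittings glue, and so $L$ decomposes.

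We now describe the closest earlier work. Over finite fields, purity is due to L. Lafforgue \cite{laf} and the number field of coefficients to Deligne \cite{delfin}. The slope bound there is due to V. Lafforgue \cite{vlaf}, and was refined by Drinfeld and Kedlaya \cite{dk}, who also treat reductive groups. We use these theorems, and our passage from gaps to polygons is modelled on Corollary 1.1.7 of \cite{dk}. The decomposition of the derived category over a finite field is in Appendix B of \cite{dri}. Over number fields, Petrov \cite{pet}, extending a result of Pridham, obtained Weil numbers at almost all places.

Over local fields, Deligne--Esnault \cite{de} and Zheng \cite{zh1,zh2} showed that integrality and compatibility, when they are assumed for a sheaf, pass to its cohomology. Our use of alterations in \S\ref{sfield} and \S\ref{szp} follows their method. Mixedness and bounds for constant and intersection coefficients are studied in \cite{hz} and \cite{lz}. In contrast to these papers, we assume nothing about the eigenvalues of $L$, and our bounds depend only on its rank.

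We do not prove the weight-monodromy conjecture, nor the decomposition theorem in mixed characteristic. These remain the main missing parts of the theory of weights over arithmetic bases. We also do not claim that the weights in (\ref{eintro}) are integers; we show that they lie in $\frac1r\z$ and are congruent modulo $\z$.

The paper is organized as follows. In \S\ref{sprel} we define spectra and slopes, recall what is known over finite fields, and prove a splitting lemma there. In \S\ref{smain} we glue splittings along a semistable fibre and prove the main theorem. In \S\ref{sappl} we apply it to mixed complexes over $\z_p$ and $\z[1/\ell]$, to local systems over number fields, and to realizations of motives.

\begin{notat}
We fix distinct primes $\ell$ and $p$, and put $\Lambda=\overline{\q}_\ell$. By $K$ we denote a finite extension of $\q_p$.

All schemes are separated, and all sheaves are constructible $\Lambda$-sheaves. A lisse sheaf is called \emph{neat} if it has a lattice whose reduction modulo $\ell^2$ is constant. Its monodromy group is then pro-$\ell$, and all quasi-unipotent elements of this group are unipotent. Any lisse sheaf becomes neat on a finite \'etale cover.

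For $X$ of finite type over $\z_p$ (for instance, a $K$-variety or an $\ff_p$-variety), $|X|$ is the set of points that are closed in their fibres. Their residue fields are finite or $p$-adic. For $x\in|X|$ there is a \emph{degree} homomorphism $\gal(k(x))\to\gal(\ff_p)=\widehat{\z}$, where $1$ corresponds to the geometric Frobenius of $\ff_p$.
\end{notat}

\section{Preliminaries: spectra, finite fields, and normal crossings}\label{sprel}

In \S\ref{ssp} we normalize Frobenius eigenvalues. In \S\ref{sff} we treat curves over finite fields, including their points at infinity. In \S\ref{snc} we recall the local structure of a neat sheaf along a normal crossings divisor.

\subsection{Spectra and slopes}\label{ssp}

\begin{defi}\label{dsp}
I. Let $\A$ be the quotient of $\overline{\z}_\ell^{\times}$ by the roots of unity, written additively. It is a $\q$-vector space. We write $[\alpha]$ for the class of $\alpha$, and put $\pp=[p]$.

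Let $\W\subset\A$ be the subgroup of classes of those algebraic $\beta$ whose complex conjugates all have absolute value $p^{w/2}$, for some $w\in\z$. We call $w$ the \emph{weight} of $[\beta]$, and extend it linearly to $\q\W$.

II. Let $\Gamma$ be a profinite group with a homomorphism $\deg:\Gamma\to\widehat{\z}$ that has open image. Let $V$ be a continuous representation of $\Gamma$ on which an open subgroup of $\ker\deg$ acts unipotently. Choose $\varphi\in\Gamma$ whose degree is a positive integer $n$. The \emph{spectrum} $\Sp(V)$ is the multiset of the elements $[\alpha]/n$, where $\alpha$ runs through the eigenvalues of $\varphi$.

III. A \emph{slope function} is a map $\nu:\A\to\mathbb{R}$ of one of the following types.

$(\infty)$ $\nu[\alpha]=\log_p|\iota\alpha|$ for an isomorphism $\iota:\Lambda\to\mathbb{C}$.

$(p)$ $\nu[\alpha]=v(\alpha)$ for a real valuation $v$ of the abstract field $\Lambda$ with $v(p)=1$.

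$(0)$ The same, with $v(p)=0$.

We always put $\delta=\nu(\pp)$; thus $\delta$ is $1$, $1$, and $0$, respectively. The values of $\nu$ on $\Sp(V)$ are the \emph{slopes} $s_1\ge\dots\ge s_r$ of $V$. We put $S_i=s_1+\dots+s_i$.
\end{defi}

\begin{rema}\label{rsp}
1. The kernel of $\deg$ acts on the semisimplification of $V$ through a finite group. Hence two choices of $\varphi$ have powers of equal degree that act on it in the same way, and $\Sp(V)$ does not depend on $\varphi$. For the same reason $\Sp(V)$ is unchanged by restriction along a homomorphism that preserves degrees. Spectra are compatible with exact sequences, duals, and tensor products, and $\Sp(\Lambda(-1))=\{\pp\}$.

2. By Grothendieck's monodromy theorem, the definition applies to the stalk of a sheaf $L$ at any $x\in|X|$. We write $\Sp_x(L)$, $s_i(x)$, and $S_i(x)$.

3. Any $c\in\A$ is the spectrum, at all points, of a lisse sheaf of rank one on $\spe\z_p$. Tensoring with its pullback is called a \emph{constant twist}.
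\end{rema}

\subsection{Curves over finite fields}\label{sff}

Let $Y$ be a smooth projective connected curve over a finite field $k$ of characteristic $p$, and let $Y^\circ\subset Y$ be a dense affine open subscheme. Let $V$ be a lisse sheaf of rank $r$ on $Y^\circ$ with unipotent local monodromy. For \emph{every} $y\in|Y|$ the action of the decomposition group defines $\Sp_y(V)$. We write $H^n$ and $H^n_c$ for the cohomology of $Y^\circ_{\bar k}$, and we fix a slope function.

\begin{pr}\label{pff}
1. The average $c$ of $\Sp_y(V)$ does not depend on $y\in|Y|$. If $V$ is irreducible, then $\Sp_y(V)-c\subset\W$. The weights of these elements form a union of strings $\{-a,-a+2,\dots,a\}$, and they are zero for $y\in Y^\circ$.

2. The slopes of $V$ take finitely many values on $|Y|$. For each $y\in|Y|$ there is a $z\in|Y|$ such that $S_i(z)\ge S_i(y)$ for all $i$, and such that consecutive slopes at $z$ of any irreducible constituent of $V$ differ by at most $\delta$.

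3. If the slopes of $V$ at all $y\in|Y|$ lie in $[a,b]$, then those of $H^0(V)$ and $H^1(V)$ lie in $[a,b+\delta]$. If all $\Sp_y(V)$ lie in one coset of $\W$, then the spectra of these two groups lie in the same coset.
\end{pr}

\begin{proof}
1. By 1.3.4 of \cite{weil2}, after a constant twist $\det V$ has finite order. If $V$ is irreducible, Theorem VII.6 of \cite{laf} then says that its eigenvalues on $Y^\circ$ are algebraic, have weight $0$, and are units at all finite places not dividing $p$. At the remaining points apply Theorem 1.8.4 of \cite{weil2}: the $n$-th graded piece of the monodromy filtration has weight $n$, for every $\iota$.

For the other assertions we use the exact sequence
\begin{equation}\label{eseq}
0\to H^0(V)\to\bigoplus_y V^{I_y}\to H^1_c(V)\to H^1(V)\to\bigoplus_y V_{I_y}(-1),
\end{equation}
where $y$ runs through the geometric points at infinity. We first prove the following claim.

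$(*)$ \emph{Let $\nu$ be of type $(p)$ or $(0)$. If the slopes of $V$ on $Y^\circ$ are $\ge a$, then so are those of $H^1_c(V)$, and those of $V$ at all $y\in|Y|$.}

Put $f=[k:\ff_p]$. The power series $\sum c_nt^n$ with $v(c_n)\ge afn$ form a ring. It contains the Euler product $L(Y^\circ,V,t)$. It also contains $\det(1-Ft\mid H^2_c(V))$, since $H^2_c(V)(1)$ is the space of geometric coinvariants. By the trace formula it contains their product $\det(1-Ft\mid H^1_c(V))$. So $H^1_c(V)$ has slopes $\ge a$.

By (\ref{eseq}) the same holds for $V^{I_y}=\ker N$, where $N$ is the logarithm of the local monodromy. Finally, $N^n$ embeds $\ker N^{n+1}/\ker N^n$ into $(\ker N)(-n)$. This proves $(*)$.

2. The sum $S_i$ for $V$ is a maximum of sums of such quantities for its constituents. So it suffices to treat the constituents, with a common $z$.

For type $(\infty)$ take $z=y$ and use assertion 1. For type $(0)$ all slopes of an irreducible sheaf on $Y^\circ$ are equal. By $(*)$, applied to the sheaf and its dual, this remains true on $Y$. Again take $z=y$.

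For type $(p)$ we apply Theorem 1.3.3 of \cite{dk} to a constant twist of each constituent $V'$. It says that the slopes of $V'$ are constant on a dense open subset, that consecutive generic slopes differ by at most $1$, and that $S_i$ is at most its generic value at all points of $Y^\circ$. Applying $(*)$ to $(\bigwedge^iV')^\vee$ extends the last inequality to $Y$. Take $z$ generic for all constituents.

3. The claim about cosets follows from assertion 1 and Theorem 3.3.1 of \cite{weil2}. The slope bound for $H^0$ is clear.

Next, $H^1_c(V)$ has slopes $\ge a$. For types $(p)$ and $(0)$ this is $(*)$. For type $(\infty)$ we may assume that $V$ is irreducible. Then $H^1_c(V)$ is an extension of $H^1(Y_{\bar k},j_*V)$ by a quotient of $\bigoplus V^{I_y}$, where $j$ is the inclusion of $Y^\circ$. The first group has the single slope $\nu(c)+1/2$, by Theorem 3.2.3 of \cite{weil2}.

Now (\ref{eseq}) shows that $H^1(V)$ has slopes $\ge a$. It is dual to $H^1_c(V^\vee(1))$, whose slopes are $\ge -b-\delta$. This gives the upper bound.
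\end{proof}

\begin{lem}\label{lsplit}
1. We have $V=\bigoplus_{c\in\A/\W}V_c$, where $\Sp_y(V_c)\subset c$ for all $y\in|Y|$.

2. Let $0<i<r$ and $m=\max_{y\in|Y|}S_i(y)$. Suppose that $s_i(y)-s_{i+1}(y)>\delta$ whenever $S_i(y)=m$. Then $S_i(y)=m$ for all $y$. Moreover, $V=A\oplus B$, where $A$ has rank $i$ and carries the $i$ largest slopes at every $y\in|Y|$.
\end{lem}

\begin{proof}
By the Hochschild--Serre sequence, $\operatorname{Ext}^1(V',V'')=0$ if the spectra of $H^0$ and $H^1$ of $\mathcal{H}om(V',V'')$ do not contain $0$. A sheaf splits according to any partition of its constituents for which there are no extensions between different parts. So assertion 1 follows from Proposition \ref{pff}(1,3).

For assertion 2, take a point where $S_i=m$, and choose $z$ for it as in Proposition \ref{pff}(2). Then $S_i(z)=m$, so at $z$ there is a gap larger than $\delta$ after the $i$-th slope. No constituent has slopes on both sides of this gap. Thus the constituents fall into upper and lower ones, and the upper ones have total rank $i$.

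The sum of the slopes of the upper constituents is $m$ at $z$, and hence at every $y$ by Proposition \ref{pff}(1). Therefore $S_i(y)\ge m$, so $S_i(y)=m$ and the gap is present at $y$. Since $s_i(y)>s_{i+1}(y)$, the upper constituents carry exactly the $i$ largest slopes at $y$.

Let $V'$ be an upper constituent and $V''$ a lower one. The slopes of $\mathcal{H}om(V',V'')$ form a finite set of numbers less than $-\delta$. By Proposition \ref{pff}(3), the slopes of its $H^0$ and $H^1$ are negative. In the same way they are positive for $\mathcal{H}om(V'',V')$. So there are no extensions in either direction.
\end{proof}

\subsection{Normal crossings}\label{snc}

Let $Z$ be a regular connected scheme that is proper over $\z_p$; it may be an $\ff_p$-scheme. Let $j:U\to Z$ be the complement of a strict normal crossings divisor $D$, and let $L$ be neat on $U$, with generic stalk $V$.

Take $z\in|Z|$ lying on $a$ branches of $D$. By Abhyankar's lemma, the fundamental group of $\spe\mathcal{O}^h_{Z,z}\setminus D$ acts on $V$ through an extension
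$$1\to\z_\ell(1)^a\to\Gamma_z\to\gal(k(z))\to1.$$
This quotient corresponds to the strict henselization with $\ell$-power roots of equations of the branches adjoined. The stalk of $R^nj_*L$ at $z$ is $H^n(\z_\ell(1)^a,V)$, by absolute purity (Expos\'e XVI of \cite{ilo}).

\begin{lem}\label{lnc}
1. For a closed point $y\in Z$ the group $\z_\ell(1)^a\subset\Gamma_y$ acts unipotently, so that $\Sp_y(L)$ is defined. If $x\in|U|$ specializes to $y$, then $\Sp_x(L)=\Sp_y(L)$. If $U$ is a $\q_p$-scheme, every closed $y$ is such a specialization.

2. If the spectra of $L$ on $|U|$ lie in a coset $c$ of $\W$, then so do the spectra of all $R^nj_*L$ on $|Z|$.
\end{lem}

\begin{proof}
1. The field $k(y)$ is finite, and a Frobenius lift acts on $\z_\ell(1)^a$ by a nontrivial power of $p$. So this group acts quasi-unipotently, and hence unipotently.

Suppose that $z\in|Z|$ specializes to $y$. The closure of $z$ is the spectrum of a henselian local ring. We obtain a map $\mathcal{O}^h_{Z,y}\to\mathcal{O}^h_{Z,z}$, and a homomorphism $\Gamma_z\to\Gamma_y$ that preserves degrees. This gives the equality of spectra.

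If $y\notin U$, there is an integral closed subscheme $T$ of dimension one that contains $y$ and meets $U$. If $U$ is a $\q_p$-scheme, the generic point of $T$ belongs to $|U|$.

2. Filter $V$ by $\Gamma_z$-stable subspaces such that $\z_\ell(1)^a$ acts trivially on the quotients. We see that the spectrum of $H^n(\z_\ell(1)^a,V)$ lies in $\Sp_y(L)+n\pp$, where $y$ is the closed specialization of $z$.

It remains to check that $\Sp_y(L)\subset c$ for $y\notin U$. Choose $T$ as above. If $T$ is flat over $\z_p$, use assertion 1. Otherwise $T$ is a curve over a finite field. The decomposition group of a point above $y$ on its normalization maps to $\Gamma_y$, and Proposition \ref{pff}(1) applies.
\end{proof}

\section{Weights and slopes over $p$-adic fields}\label{smain}

In \S\ref{sglue} we show that splittings on the components of a semistable fibre glue if they are distinguished by their spectra. In \S\ref{scurve} we deduce the maximum principle for curves. The main theorem is stated in \S\ref{stheo} and proved there, except for the assertion on the field of coefficients, which is proved in \S\ref{sfield}.

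\subsection{Gluing along a semistable fibre}\label{sglue}

Let $L$ be a lisse sheaf on a smooth connected curve $C$ over $K$. We say that $(C,L)$ has a \emph{good model} if $L$ is neat and $C$ is the complement of a strict normal crossings divisor $D$ in a regular projective flat $\mathcal{O}_K$-scheme $\cc$ whose special fibre $Y$ is reduced. By semistable reduction for pointed curves, a good model exists after we pass to a connected finite \'etale Galois cover of $C$ and enlarge $K$ accordingly.

Fix a good model. The curve $Y$ is connected, and its components $Y_v$ are smooth.

\begin{lem}\label{lglue}
For each $v$ there is a lisse sheaf $L_v$, with unipotent local monodromy, on a dense affine open subscheme of $Y_v$, such that the following statements hold.

1. $\Sp_y(L_v)=\Sp_y(L)$ for all $y\in|Y_v|$.

2. Suppose that subsets $\Sigma_y\subset\A$ are given for $y\in|Y|$, and that no element of $\Sp_y(L)\cap\Sigma_y$ differs by $\pm\pp$ from an element of $\Sp_y(L)\setminus\Sigma_y$. Suppose that $L_v=A_v\oplus B_v$ for every $v$, where $\Sp_y(A_v)\subset\Sigma_y$ and $\Sp_y(B_v)\cap\Sigma_y=\emptyset$ for all $y\in|Y_v|$.

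Then $L=A\oplus B$, where $\Sp_y(A)\subset\Sigma_y$ and $\Sp_y(B)\cap\Sigma_y=\emptyset$ for all $y\in|Y|$.
\end{lem}

\begin{proof}
1. Let $V$ be the generic stalk of $L$. The decomposition group of the divisor $Y_v$ acts on $V$ through an extension $G_v$ of $\gal(k(Y_v))$ by $\z_\ell(1)$. A uniformizer $\pi$ of $K$ is a uniformizer along $Y_v$, so a compatible system of $\ell$-power roots of $\pi$ splits this extension. We obtain a representation $L_v$ of $\gal(k(Y_v))$ on $V$. The logarithm of the action of $\z_\ell(1)$ is a morphism $N_v:L_v\to L_v(-1)$.

Let $y\in|Y_v|$, and let $H_y\subset G_v$ be the preimage of a decomposition group at $y$. There is a natural homomorphism $H_y\to\Gamma_y$ that preserves degrees. Its image is the decomposition group of $Y_v$ in the tower that defines $\Gamma_y$.

Choose regular parameters $s,t$ at $y$ such that $Y_v$ is given by $s=0$, and $D$ by $s=0$ or by $st=0$. The rings of the tower are regular local rings obtained by adjoining roots of $s$, respectively of $s$ and $t$. Each of them has exactly one prime above $(s)$. Hence
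\begin{equation}\label{esurj}
H_y\to\Gamma_y\ \text{ is surjective.}
\end{equation}
If $D$ has only one branch at $y$, we can take $s=\pi$. The inertia group of $y$ in $\gal(k(Y_v))$ fixes the chosen roots of $\pi$, so it maps trivially to $\Gamma_y$. Thus $L_v$ is unramified at all such $y$. The unipotence of local monodromy and assertion 1 follow from Lemma \ref{lnc}(1) and Remark \ref{rsp}(1).

2. Let $j:C\to\cc$ be the inclusion, and put $\mathcal{F}=(j_*\mathcal{E}nd\,L)|_Y$. By proper base change, $\en(L)=H^0(Y,\mathcal{F})$ as rings.

The geometric stalk of $\mathcal{F}$ at $y$ consists of the invariants of $\ker(\deg)\subset\Gamma_y$ in $\en(V)$. By (\ref{esurj}) these are also the invariants of $\ker(\deg)\subset H_y$. So $\mathcal{F}|_{Y_v}$ is the direct image of its restriction to the generic point of $Y_v$. Consequently $H^0(Y_v,\mathcal{F})$ consists of the endomorphisms of $L_v$ that commute with $N_v$.

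The components $A_v\to B_v(-1)$ and $B_v\to A_v(-1)$ of $N_v$ vanish, since their sources and targets have disjoint spectra. So the projector $e_v$ onto $A_v$ is a section of $\mathcal{F}$ over $Y_v$.

The value of $e_v$ at $y$ is a $\Gamma_y$-equivariant projector. The spectrum of its image lies in $\Sigma_y$, and that of its kernel lies outside $\Sigma_y$. There is only one such projector, as one sees from the generalized eigenspaces of a Frobenius lift. Hence the $e_v$ agree at the nodes, and they define an idempotent in $\en(L)$.
\end{proof}

\subsection{The maximum principle for curves}\label{scurve}

We call a sheaf \emph{potentially unramified} at a point with $p$-adic residue field if the inertia group acts on the stalk through a finite quotient.

\begin{pr}\label{pcurve}
Let $L$ be lisse of rank $r$ on a smooth connected $K$-curve $C$.

1. The average of $\Sp_x(L)$ does not depend on $x\in|C|$. We have $L=\bigoplus_{c\in\A/\W}L_c$, where $\Sp_x(L_c)\subset c$ for all $x$.

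2. Fix a slope function. The slopes of $L$ take finitely many values on $|C|$. If $L$ is indecomposable and $0<i<r$, then there is a point $x$ at which $S_i$ is maximal and $s_i(x)-s_{i+1}(x)\le\delta$.

3. Suppose that $L$ is irreducible and potentially unramified at all $x\in|C|$. Then, for any slope function of type $(\infty)$, all slopes of $L$ at all points are equal.
\end{pr}

\begin{proof}
Choose a Galois cover with a good model. By Lemmas \ref{lnc}(1) and \ref{lglue}(1), the multisets $\Sp_x(L)$ for $x\in|C|$ are exactly the multisets $\Sp_y(L_v)$ for $y\in|Y_v|$. The decompositions that we construct on the cover are characterized by the spectra of their stalks. So they are invariant under the Galois group, and they descend to $C$.

1. The average is constant on each $Y_v$ by Proposition \ref{pff}(1), and $Y$ is connected. To split off $L_c$, combine Lemma \ref{lsplit}(1) with Lemma \ref{lglue}(2) for $\Sigma_y=c$. The condition on $\Sigma_y$ holds since $\pp\in\W$.

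2. Finiteness follows from Proposition \ref{pff}(2). Let $m$ be the maximum of $S_i$. Suppose that $s_i-s_{i+1}>\delta$ wherever $S_i=m$.

If $Y_v$ contains a point with $S_i=m$, then Lemma \ref{lsplit}(2) shows that $S_i=m$ on all of $Y_v$, including its nodes. Since $Y$ is connected, the lemma applies to every $L_v$. Put $\Sigma_y=\{a:\nu(a)\ge s_i(y)\}$. The gap at $y$ is larger than $\nu(\pp)$, so Lemma \ref{lglue}(2) applies. It yields a direct summand of $L$ of rank $i$, which is a contradiction.

3. On the cover $L$ is neat, so its stalks are unramified. If $x$ specializes to $y$, the inertia group at $x$ maps to $\z_\ell(1)^a\subset\Gamma_y$ via the valuations at $x$ of the equations of the branches. These valuations are positive. Taking $y$ on a single branch, we see that the monodromy around each $Y_v$ is trivial. Taking $y$ on a horizontal component of $D$, we then get the same for that component. So $L$ extends to a lisse sheaf on $\cc$.

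The restriction of this sheaf to $Y$ is $\iota$-mixed by Proposition \ref{pff}(1). By Theorem 3.4.1(i,ii) of \cite{weil2}, it has a filtration by lisse subsheaves with pointwise $\iota$-pure quotients. Since $\pi_1(Y)=\pi_1(\cc)$, this filtration extends to $\cc$.

The pullback of $L$ to the cover is semisimple. Hence it is a direct sum of sheaves each of which has a single slope. The decomposition by slopes descends to $C$, so only one slope occurs.
\end{proof}

The following standard consequence of Bertini's theorem reduces the general case to curves.

\begin{lem}\label{lbert}
Let $L$ be lisse on a normal connected $K$-variety $X$, and let $x_1,x_2\in|X|$. There is a smooth connected curve $C\to X$ whose image contains $x_1$ and $x_2$, such that $L$ and $L|_C$ have the same monodromy group.
\end{lem}

\begin{proof}
We may replace $X$ by $X\times\mathbb{A}^2$, and then by a proper birational modification; both steps are surjective on fundamental groups. So we may assume that $X$ is smooth and quasi-projective of dimension $d\ge2$. After blowing up points above $x_1$ and $x_2$, it suffices to find a curve that meets two given projective divisors.

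The monodromy group $G$ is a compact $\ell$-adic Lie group, so its Frattini subgroup $\Phi$ is open (\S10.6 of \cite{ser}). Let $X'\to X$ be the corresponding $G/\Phi$-cover. Intersect $X$ with a general $K$-rational linear subspace of codimension $d-1$. The result is a smooth curve $C$ that meets both divisors.

By Theorem 6.3 of \cite{jou}, applied to the geometric components of $X'$, the preimage of $C$ in $X'$ is connected. Thus $\pi_1(C)$ maps onto $G/\Phi$, and hence onto $G$.
\end{proof}

\subsection{The main theorem}\label{stheo}

\begin{theo}\label{tmain}
Let $X$ be a normal connected scheme that is flat and of finite type over $\z_p$; for instance, $X$ can be a normal connected $K$-variety. Let $L$ be a lisse sheaf of rank $r>0$ on $X$.

I. The average of $\Sp_x(L)$ does not depend on $x\in|X|$. If $L$ is indecomposable, all $\Sp_x(L)$ lie in one coset of $\W$.

II. Suppose that $L$ is indecomposable and that this average is zero. The latter holds if $\det L$ has finite order, and it can always be achieved by a constant twist.

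1. The Frobenius eigenvalues at all $x\in|X|$ are Weil numbers. Their weights lie in $\frac1r\z$ and are all congruent modulo $\z$. The eigenvalues are units at all finite places not dividing $p$.

2. For every slope function, every $x\in|X|$, and $0\le i\le r$, we have
$$S_i(x)\le\delta\,\frac{i(r-i)}2 .$$

3. Suppose that $L$ is irreducible. Then all its weights at all points are zero if and only if $L$ is potentially unramified at all closed points of $X_{\q_p}$.

4. There is a number field $E\subset\Lambda$ such that $\det(1-t\varphi\mid L_x)\in E[t]$ for all $x\in|X|$ and all $\varphi\in\gal(k(x))$ of positive integral degree.

III. Suppose that the Zariski closure $G$ of the monodromy group of $L$ is connected and reductive. Fix a slope function. Let $\nu_x$ be the dominant real coweight of $G$ defined by the slopes of the semisimple part of a Frobenius lift at $x$. Let $\rho^\vee$ be half the sum of the positive coroots. Then
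$$\langle\omega,\nu_x\rangle\le\delta\,\langle\omega,\rho^\vee\rangle$$
for all $x\in|X|$ and all dominant $\omega$ in the root lattice.
\end{theo}

\begin{proof}
The generic fibre of $X$ is connected, and its fundamental group maps onto that of $X$. Each closed point of the special fibre is a specialization of a point of $|X_{\q_p}|$, and the two points have the same spectrum. So, except in assertion II.4, we may assume that $X$ is a $\q_p$-variety. By Lemma \ref{lbert} we may then assume that it is a smooth curve.

I. This is Proposition \ref{pcurve}(1).

II.2. Let $M_i=\max_xS_i(x)$; then $M_0=M_r=0$. For $0<i<r$ choose $x$ as in Proposition \ref{pcurve}(2). We have
$$2M_i-M_{i-1}-M_{i+1}\le 2S_i(x)-S_{i-1}(x)-S_{i+1}(x)=s_i(x)-s_{i+1}(x)\le\delta .$$
Thus the sequence $u_i=M_i-\delta\,i(r-i)/2$ satisfies $2u_i\le u_{i-1}+u_{i+1}$. Since $u_0=u_r=0$, all $u_i\le0$.

II.1. By assertion I the spectra lie in a coset $c+\W$. Each of them has sum zero, so $rc\in\W$. This gives the statements about Weil numbers and weights.

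Any valuation of $\overline{\q}$ at a finite place not dividing $p$ extends to a valuation of $\Lambda$ of type $(0)$. For it, assertion II.2 gives $s_1(x)\le0$. Since the slopes have sum zero, they all vanish.

II.3. The monodromy operator at a $p$-adic point lowers weights by $2$, so it vanishes if all weights are zero. The converse is Proposition \ref{pcurve}(3).

II.4 is proved in \S\ref{sfield}.

III. Let $\alpha_i$ be the simple roots, and let $\omega_i$ be the fundamental weights in their rational span. Choose $n>0$ such that $n\omega_i$ lies in the root lattice. The irreducible representation of highest weight $n\omega_i$ defines an irreducible lisse sheaf $L_i$ of rank at least $2$.

In this representation the highest weight has multiplicity one, the weight $n\omega_i-\alpha_i$ occurs, and all the remaining weights are below the latter. So for $L_i$ we have
$$s_1(x)=n\langle\omega_i,\nu_x\rangle,\qquad s_1(x)-s_2(x)=\langle\alpha_i,\nu_x\rangle .$$
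Put $M_i=\max_x\langle\omega_i,\nu_x\rangle$ and $\mu=\sum_iM_i\alpha_i^\vee$. Proposition \ref{pcurve}(2) gives a point $x_i$ with $\langle\omega_i,\nu_{x_i}\rangle=M_i$ and $\langle\alpha_i,\nu_{x_i}\rangle\le\delta$.

Modulo central coweights, $\mu-\nu_{x_i}$ is a nonnegative combination of the $\alpha_j^\vee$ with $j\ne i$. Therefore
$$\langle\alpha_i,\mu\rangle\le\langle\alpha_i,\nu_{x_i}\rangle\le\delta=\langle\alpha_i,\delta\rho^\vee\rangle\quad\text{for all } i.$$
Our $\omega$ is a nonnegative combination of the $\omega_i$, and also of the $\alpha_i$. Hence $\langle\omega,\nu_x\rangle\le\langle\omega,\mu\rangle\le\delta\langle\omega,\rho^\vee\rangle$.
\end{proof}

\begin{rema}
1. Weights are twice the slopes of type $(\infty)$, so assertion II.2 contains both inequalities (\ref{eintro}). In particular, all weights lie in $[1-r,r-1]$.

2. The bounds of assertion II.2 are sharp for all $r$ and $i$. Let $H$ be the first cohomology of the Legendre family over $\mathbb{P}^1_K\setminus\{0,1,\infty\}$. The sheaf $\operatorname{Sym}^{r-1}H$ is geometrically irreducible, and a constant twist of it has trivial determinant. At a point with non-integral $j$-invariant, the spectrum of this twist is $\{\frac{r-1}2\pp,\frac{r-3}2\pp,\dots,\frac{1-r}2\pp\}$.

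The same example shows that purity, which is automatic over finite fields, needs the hypothesis of assertion II.3.

3. Assertion III applies to any semisimple $L$ after we pass to a finite \'etale cover.
\end{rema}

\subsection{The field of coefficients}\label{sfield}

\begin{proof}[Proof of Theorem \ref{tmain}(II.4)]
We use Theorem 3.1 of \cite{delfin}: if a sheaf on a scheme of finite type over $\ff_p$ has algebraic Frobenius eigenvalues, then its Frobenius traces lie in one number field. This settles the special fibre of $X$.

On the generic fibre it suffices to consider traces. We will only use that the spectra of $L$ lie in one coset of $\W$ inside $\q\W$. This property passes to subschemes. So by noetherian induction we may assume that $X$ is smooth and connected over $\q_p$, and we only have to treat a dense open subscheme of it.

Compactify $X$ over $\z_p$, and apply de Jong's equivariant alteration theorem (\S5 of \cite{dj2}) to a Galois cover on which $L$ is neat. We obtain $j:U\to Z$ as in \S\ref{snc}, together with an action of a finite group $G$ and an invariant map $U\to X$. This map is a $G$-torsor over a dense open $X_1\subset X$. Let $M$ be the restriction of $Rj_*(L|_U)$ to the special fibre $Y$ of $Z$. It is $G$-equivariant, and its Frobenius eigenvalues are algebraic by Lemma \ref{lnc}(2).

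Take $x\in|X_1|$ and an element $\varphi\in\gal(k(x))$ of degree $n>0$. Choose a geometric point $\bar u$ of $U$ above $x$. Then $\varphi\bar u=g\bar u$ for some $g\in G$. The specialization $\bar y$ of $\bar u$ is fixed by $\sigma=g^{-1}F^n$, where $F$ is the geometric Frobenius of $\ff_p$. The description of stalks in \S\ref{snc}, together with the filtration used in the proof of Lemma \ref{lnc}(2), gives
$$\sum_m(-1)^m\tr(\sigma\mid\mathcal{H}^m(M)_{\bar y})=\tr(\varphi\mid L_x)\cdot\det(1-\sigma\mid\Lambda(-1)^a).$$
On $\Lambda(-1)^a$ the element $\sigma$ acts as $p^n$ times a permutation matrix. So the determinant is a nonzero integer. It remains to show, for each of the finitely many $g$ and $m$, that the traces on the left lie in one number field.

Put $H=\langle g\rangle$, and stratify $Y$ by $H$-stable affine subschemes $S$. Let $h:S\to S/H$ be the quotient map. Write $h_*\mathcal{H}^m(M)=\bigoplus_\chi M_\chi$, where $\chi$ runs through the characters of $H$. For $\bar y$ in $S$, all points of the orbit $H\bar y$ are fixed by $\sigma$. They give the same trace, since $\sigma$ commutes with $H$. Hence
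$$\#(H\bar y)\cdot\tr(\sigma\mid\mathcal{H}^m(M)_{\bar y})=\sum_\chi\chi(g)^{-1}\tr(F^n\mid (M_\chi)_{h(\bar y)}).$$
We conclude by applying Deligne's theorem to the sheaves $M_\chi$.
\end{proof}

\section{Applications to mixed complexes, number fields, and motives}\label{sappl}

In \S\ref{szp} we prove that all complexes over $\z_p$ are mixed up to constant twists. In \S\ref{snf} we consider bad places of number fields. In \S\ref{smot} we relate the resulting categories to the Chow weight structure.

\subsection{Mixed complexes over $\z_p$}\label{szp}

For $X$ of finite type over $\z_p$ and $c\in\A/\W$, let $D(X)_c\subset D^b_c(X,\Lambda)$ consist of the complexes whose cohomology sheaves have spectra in $c$ at all $x\in|X|$. These are thick subcategories. We put $D^b_m(X)=D(X)_{\W}$ and call its objects \emph{mixed}. Each $D(X)_c$ is a constant twist of $D^b_m(X)$.

An irreducible lisse sheaf on a normal $\ff_p$-variety is a constant twist of a pure one (Proposition VII.7 of \cite{laf}; see also \S1 of \cite{delfin}). So for $\ff_p$-schemes our definition agrees with the usual one.

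\begin{theo}\label{tzp}
1. The categories $D^b_m(-)$ are stable under Verdier duality and the six operations.

2. $D^b_c(X,\Lambda)=\bigoplus_{c\in\A/\W}D(X)_c$. In particular, every indecomposable complex is a constant twist of a mixed one.
\end{theo}

\begin{proof}
1. Stability under $f^*$ and $\otimes$ is clear.

For $Rf_!$, the usual d\'evissage and base change reduce us to a lisse sheaf $L$ on a smooth curve $C$ over a finite or $p$-adic field. In the first case we apply Theorem 3.3.1 of \cite{weil2}. In the second case, by Poincar\'e duality, it suffices to show that $H=H^n(C_{\bar K},L)$ is mixed.

Pass to a cover and enlarge $K$, so that there is a good model and the inertia group $I_K$ acts unipotently on $H$. Then $H^{I_K}$ is a quotient of $H^n(C_{K^{nr}},L)=H^n(Y_{\bar k},Rj_*L)$. The latter is mixed by Lemma \ref{lnc}(2) and the finite field case. Since $\Sp(H)\subset\Sp(H^{I_K})+\z\pp$, the group $H$ is mixed.

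Next we treat the duality $\mathbb{D}$. The question is local, so after extension by zero we may assume that $X$ is proper. We use noetherian induction on the support. It suffices to consider a mixed lisse sheaf $L$ on a sufficiently small dense open subscheme of an integral closed $T\subset X$, extended by zero.

By Theorems 4.1 and 6.5 of \cite{dj1}, there is an alteration $h:Z\to T$, and $j:U\to Z$ as in \S\ref{snc}, such that $h^*L$ is lisse and neat on $U$. The complex $M=Rh_*j_!h^*L$ is mixed. By absolute purity, $\mathbb{D}M$ is a shifted Tate twist of $Rh_*Rj_*h^*L^\vee$. This is mixed by Lemma \ref{lnc}(2) and the case of $Rf_!$. Over a smaller dense open subscheme of $T$, the sheaf $L$ is a direct summand of $M$. The inductive assumption now yields the claim.

Finally, $Rf_*=\mathbb{D}Rf_!\mathbb{D}$, $f^!=\mathbb{D}f^*\mathbb{D}$, and $R\mathcal{H}om(A,B)=\mathbb{D}(A\otimes\mathbb{D}B)$.

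2. The category $D^b_c(X,\Lambda)$ is generated by extensions by zero of irreducible lisse sheaves on normal connected subschemes. Each of these belongs to some $D(X)_c$. This follows from Theorem \ref{tmain}(I) if the subscheme is flat, and from the result recalled above otherwise.

It remains to prove orthogonality. Let $A\in D(X)_c$ and $B\in D(X)_{c'}$, where $c\ne c'$. By assertion 1, the direct image $M$ of $R\mathcal{H}om(A,B)$ belongs to $D(\spe\z_p)_{c'-c}$. So $1$ is not a Frobenius eigenvalue of $M$ at the closed point, and
$$R\operatorname{Hom}(A,B)=R\Gamma(\spe\z_p,M)=R\Gamma(\spe\ff_p,M)=0. \qedhere$$
\end{proof}

\subsection{Bad places of number fields}\label{snf}

\begin{coro}\label{cnf}
Let $X$ be a normal geometrically connected variety over a number field $F$.

1. Let $L$ be a geometrically indecomposable lisse sheaf of rank $r$ on $X$, with determinant of finite order. Let $x$ be a closed point, and let $u\nmid\ell$ be any finite place of $F(x)$. Then the Frobenius eigenvalues of $L_x$ at $u$ are Weil numbers, are units away from the residue characteristic of $u$, and satisfy (\ref{eintro}).

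2. Let $x\in X(F)$. Every finite-dimensional $\gal(F)$-subrepresentation of the ring of functions on the $\ell$-adic pro-algebraic completion of $\pi_1(X_{\bar F},x)$ is mixed, with integer weights, at every finite place $u\nmid\ell$.
\end{coro}

\begin{proof}
1. The geometric fundamental group does not change when we pass from $F$ to a completion. So Theorem \ref{tmain}(II) applies over the completion.

2. By \S2 of \cite{pet}, such a representation is contained in the dual of the span of the geometric monodromy group in $\en(L_x)$, for some lisse $L$ on $X$. Write $L|_{X_{F_u}}=\bigoplus L_a$ with all $L_a$ indecomposable. The span lies in $\bigoplus\en((L_a)_x)$, which is mixed by Theorem \ref{tmain}(I).
\end{proof}

\subsection{Mixed complexes over $\z[1/\ell]$ and the Chow weight structure}\label{smot}

Let $X$ be of finite type over $\z[1/\ell]$. Call a complex on $X$ \emph{mixed at all primes} if its pullback to $X_{\z_p}$ is mixed for every $p\ne\ell$. Say that such a complex $M$ has weights $\le0$ if each $\mathcal{H}^n(M)$ has weights $\le n$ at all closed points of $X$. Say that it has weights $\ge0$ if $\mathbb{D}M$ has weights $\le0$.

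\begin{pr}\label{pz}
1. The complexes that are mixed at all primes are stable under duality and the six operations. The functors $f^*$ and $Rf_!$ preserve weights $\le0$, and the functors $f^!$ and $Rf_*$ preserve weights $\ge0$.

2. Let $L$ be lisse on a normal flat $X$. Then $L$ is mixed at all primes if, for each $p\neq\ell$, it is mixed at one point of each connected component of $X_{\z_p}$. If $L$ is indecomposable on each connected component of $X_{\overline{\q}}$, then $\mathcal{E}nd\,L$ is mixed at all primes.

3. The $\ell$-adic realization of any constructible Beilinson motive over $X$ is mixed at all primes. The realization sends motives of Chow weights $\le0$ (resp. $\ge0$), in the sense of \cite{bon}, to complexes of weights $\le0$ (resp. $\ge0$).
\end{pr}

\begin{proof}
1. The operations commute with the regular base change $\spe\z_p\to\spe\z[1/\ell]$. So we can apply Theorem \ref{tzp}(1). The estimate for $f^*$ is clear, and the one for $Rf_!$ is Theorem 3.3.1 of \cite{weil2}. The other two are dual to these.

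2. Apply Theorem \ref{tmain}(I) to the indecomposable summands of $L$ on each connected component of $X_{\z_p}$.

3. The realization commutes with the six operations (\S7.2 of \cite{cd}). By Theorem 2.1.1 of \cite{bon}, the Chow weight structure is generated by the motives $f_*\q_Z(n)[2n]$, where $Z$ is regular and $f$ is projective. Their realizations are mixed at all primes and have weights $\le0$, by assertion 1. By absolute purity their duals have the same form, so they also have weights $\ge0$. Both weight conditions are stable under extensions and retracts, and the result follows.
\end{proof}

\begin{rema}
Suppose that a Galois representation of a number field is mixed at almost all places. It is not known whether it must be mixed at the remaining places not dividing $\ell$, and our method does not address this. Assertion 2 shows that this is the only obstruction: if it always holds, then every sheaf that is mixed in Deligne's sense on a scheme of finite type over $\z[1/\ell]$ is mixed at all primes. To see this, stratify the scheme and test each flat stratum at a closed point of its generic fibre.
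\end{rema}

\end{document}
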